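\documentclass{scrartcl}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[thm]{Question}

\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\FF}{\mathbb F}
\newcommand{\LL}{\mathbb L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\BM}{\mathrm{BM}}
\newcommand{\sm}{\setminus}
\newcommand{\wt}{\widetilde}
\newcommand{\Vc}{V^{\mathrm c}}
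\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Pol}{Pol}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\eu}{eu}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\coker}{coker}

\title{Homology of Hilbert schemes of points on an arbitrary locally planar curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For an integral locally planar curve, Rennemo constructed a Weyl algebra action on the homology of the Hilbert schemes of points and identified the lowest weight space with the homology of the compactified Jacobian. We remove the integrality hypothesis, allowing any number of components with any multiplicities. The compactified Jacobian becomes a stack, and we show that it has the homology of a stack of higher rank sheaves on the reduced curve.

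For an $r$-fold multiple of an integral curve $D$, we also prove that the cohomology of the Hilbert schemes is finitely generated over $2r$ creation operators. Its rank is the $r$-th power of the total Betti number of the compactified Jacobian of $D$.
\end{abstract}

\section{Introduction}
Let $C$ be a proper complex curve which is locally planar, that is, analytically locally a divisor in $\CC^2$. It may be reducible and non-reduced. Put $D=C_{\mathrm{red}}$, let $D_1,\dots,D_\ell$ be the components of $D$, and let $m_i$ be the multiplicity of $C$ along $D_i$. Homology has rational coefficients unless stated otherwise.

Let $\cJ_n$ be the stack of pure sheaves $K$ on $C$ which are invertible at the generic points and have $\chi(K)=\chi(\cO_C)-n$. Taking ideal sheaves defines the Abel--Jacobi map $AJ:C^{[n]}\to\cJ_n$ on the Hilbert scheme of $n$ points. Let $\cM_n$ be the stack of torsion free sheaves on $D$ with rank $m_i$ on $D_i$ and the same Euler characteristic. No stability condition is imposed. We write $J$ and $M$ for the rigidifications of $\cJ_0$ and $\cM_0$ by the scalar automorphisms.

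If $C$ is integral, then $J=M$ is the usual compactified Jacobian, and $H_*(C^{[n]})$ is expressed in terms of $H_*(J)$ by the Macdonald formula of \cite{MY,MS,Ren}. In general $J$ need not be of finite type, and $AJ$ need not be surjective for any $n$. The formula nevertheless survives.

\begin{prop}\label{macdonald}
There is an isomorphism $H_*(J)\cong H_*(M)$ and a decreasing filtration $F$ on this space such that, as homologically graded vector spaces,
\[
H_*(C^{[n]})\cong\bigoplus_{m\le n}\gr_F^mH_*(J)\otimes\Sym^{n-m}(\QQ\oplus\QQ[2]).
\]
\end{prop}

\subsection{Algebra action}
Put $V(C)=\bigoplus_nH_*(C^{[n]})$. For each $\gamma\in H^{\mathrm{even}}(C)$ we will define operators $\mu_\pm(\gamma)$ on $V(C)$, which add or remove one point. Write $\int_C$ for evaluation on $[C]=\sum m_i[D_i]$, and define $\eta_i\in H^2(C)$ by $\int_{D_j}\eta_i=\delta_{ij}/m_i$. We set
\[
\mu_\pm[C]=\mu_\pm(1),\qquad \mu_\pm[\pt]=\mu_\pm(\eta_1),\qquad x_i=\mu_+(\eta_i).
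\]

\begin{thm}\label{main}
Let $C$ be any proper locally planar curve.
\begin{enumerate}[(i)]
\item We have $[\mu_-(\gamma'),\mu_+(\gamma)]=(\int_C\gamma\gamma')\,\id$, and operators of the same sign commute. In particular $\mu_\pm[\pt]$ and $\mu_\pm[C]$ generate a Weyl algebra, with
\[
[\mu_-[\pt],\mu_+[C]]=[\mu_-[C],\mu_+[\pt]]=\id.
\]
\item If $W=\ker\mu_-[\pt]\cap\ker\mu_-[C]$, then $W\otimes\QQ[\mu_+[\pt],\mu_+[C]]\to V(C)$ is an isomorphism.
\item The map $AJ_*$ is injective and identifies $\bigoplus_{n\in\ZZ}H_*(\cJ_n)$ with $V(C)[x_1^{-1},\dots,x_\ell^{-1}]$. The operators $x_i-x_1$ preserve $W$, and there is an induced isomorphism
\[
W\big[(1+x_i-x_1)^{-1}: 2\le i\le \ell\big]\cong H_*(J).
\]
In particular $W\cong H_*(J)$ whenever $C$ is irreducible.
\item We have $H_*(\cJ_n,\ZZ)\cong H_*(\cM_n,\ZZ)$ for all $n$, and $H_*(J)\cong H_*(M)$.
\end{enumerate}
\end{thm}
For integral $C$, parts (i)--(iii) give the statement of \cite[Thm.\ 1.2]{Ren}.

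\subsection{On the proof}
The argument in \cite{Ren} uses a smooth point of $C$, a deformation of $C$ with smooth relative Hilbert schemes, and the projective bundle $C^{[n]}\to J$ for large $n$. None of these is available in general.

We work instead on an analytic surface containing $C$, and build the creation operators from localised Euler classes. The homology of $\cJ_n$ is the limit of that of the Hilbert schemes under adding Cartier divisors. The key to (iii) is that adding a Cartier divisor and adding its points one at a time differ by a locally nilpotent operator.

For (iv) we model both stacks by spaces of lattices in the ring of fractions of $C$. A large unipotent group is used to show that both spaces have the homology of their intersection.

\subsection{Multiple curves}
Suppose that $C$ is irreducible of multiplicity $r$. For $r>1$ the space $W$ is infinite dimensional, and more operators are needed to recover a finiteness statement.

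Nakajima's operators $\mu_{-k}(\gamma)$, which remove a punctual subscheme of length $k$, act on $V(C)$ and commute. Let $a_k$ and $b_k$ be the duals of $\mu_{-k}(1)$ and $\mu_{-k}(\eta_1)$. They make $\Vc(C)=\bigoplus_nH^*(C^{[n]})$ a module over
\[
A=\QQ[a_1,\dots,a_r,b_1,\dots,b_r].
\]
Let $J_D$ be the compactified Jacobian of $D$, and put $\beta=\dim H^*(J_D)$. Let $U\subset C$ be the complement of a general point.

\begin{thm}\label{multiple}\leavevmode
\begin{enumerate}[(i)]
\item There are commuting operators $\xi_1,\dots,\xi_r$ on $V(U)=\bigoplus_nH_*(U^{[n]})$ such that $[\mu_{-k}(1),\xi_l]=(-1)^{k-1}k\,\delta_{kl}$. The space $W^\circ=\bigcap_{k\le r}\ker\mu_{-k}(1)\subset V(U)$ is finite dimensional, and $V(U)=W^\circ\otimes\QQ[\xi_1,\dots,\xi_r]$.
\item The $A$-module $\Vc(C)$ is finitely generated of rank $\beta^r$, and $\dim W^\circ\ge\beta^r$. In particular
\begin{equation}\label{series}
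\sum_{n,i}\dim H^i(C^{[n]})\,v^nt^i=\frac{N(v,t)}{\prod_{k=1}^r(1-v^kt^{2k-2})(1-v^kt^{2k})}
\end{equation}
for a polynomial $N$ with $N(1,1)=\beta^r$.
\item If $\dim W^\circ=\beta^r$, then $\Vc(C)$ is free over $A$. This holds if every singularity of $D$ is a node or has the form $x^a=y^b$ with $a,b$ coprime.
\end{enumerate}
\end{thm}

For $r=1$ the module is always free, by Theorem \ref{main}. We have not been able to settle the general case.

\begin{question}
Is $\Vc(C)$ free over $A$ for every irreducible $C$?
\end{question}

\subsection{Application to punctual Hilbert schemes}
Let $f$ define a reduced plane curve germ with $b$ branches. Huang, Jiang and Oblomkov \cite[\S1.1]{HJO1} conjecture that the series below is a polynomial over the Grothendieck ring of varieties. Theorem \ref{multiple} gives this after passing to Hodge--Deligne polynomials.

\begin{cor}\label{punctual}
For every $r$, the Hodge--Deligne realisation of
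\[
\prod_{k=1}^r(1-\LL^{k-1}v^k)^b\cdot\sum_n\big[\Hilb^n(\{f^r=0\},0)\big]v^n
\]
is a polynomial in $v$.
\end{cor}

\subsection{Relation to existing work}
For reduced curves, Kivinen \cite{Kiv} proved parts (i) and (ii) of Theorem \ref{main}. Migliorini, Shende and Viviani \cite{MSV} proved a different Macdonald formula for such curves, involving fine compactified Jacobians of subcurves. Zhao \cite{Zha} obtains a Weyl relation for point modifications of pairs on $\PP^2$ and $\PP^1\times\PP^1$, over linear systems which include non-reduced curves. It holds in a quotient category and is used there to prove a support theorem.

Garner and Kivinen \cite{GK} realise Hilbert schemes of possibly non-reduced germs as generalised affine Springer fibres. Thickened nodes are studied in \cite{Lua,HJO2}. The papers \cite{HJO1,HJO2} conjecture a motivic identity between Hilbert schemes of thickened germs and higher rank Quot schemes of reduced germs, and \cite{HJO2} proves it for the node. Theorem \ref{main} (iv) is a counterpart in stable homology, valid for all planar singularities. The rank $\beta^r$ is an analogue of exponential growth in coloured link homology \cite{Wed}.

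Several of our tools are borrowed. The correspondences come from \cite{Gro,Nak}, our $\mu_+$ is a localised form of an operator of Lehn \cite{Leh}, and the use of quadruples in Section \ref{sec:rel} follows Negu\c t \cite{Neg}. Approximating a stack of sheaves by Quot schemes goes back to \cite{BGL}. Stratifying sheaves by their extension to the normalisation is the method of \cite{HJO1}. Weyl algebras acting on the cohomology of stacks of sheaves also appear in \cite{HMMS}.

\subsection{Outline of the paper}
Section \ref{sec:def} defines the operators. Section \ref{sec:main} deduces parts (ii) and (iii) of Theorem \ref{main} from part (i), which is proved in Section \ref{sec:rel}. Part (iv) is proved in Section \ref{sec:reduced}. Section \ref{sec:multiple} treats multiple curves.

\section{Definition of the operators}\label{sec:def}

\subsection{The ambient surface}
The local ring of $C$ at the generic point of $D_i$ has principal maximal ideal, so it is $\CC(D_i)[e]/(e^{m_i})$. We may therefore fix a finite set $\Sigma\subset C$, containing the singular points of $D$ and meeting every component, and an isomorphism
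\begin{equation}\label{split}
C\sm\Sigma\cong\coprod_i(D_i\sm\Sigma)\times\Spec\CC[e]/(e^{m_i}).
\end{equation}
We are free to enlarge $\Sigma$.

\begin{lemma}
The curve $C$ is a divisor in a smooth complex analytic surface $S$.
\end{lemma}
\begin{proof}
By \eqref{split}, $C\sm\Sigma$ is a divisor in $S_0=(D\sm\Sigma)\times\CC$. Each point of $\Sigma$ has a neighbourhood which is a divisor in a ball. Shrink these pieces of $C$ so that they overlap in disjoint thickened annuli.

Over such an annulus in $D_i$, extend the two coordinates of the ball to $S_0$. If $m_i>1$, the resulting map is automatically a local isomorphism along the annulus. If $m_i=1$, we arrange this by taking its $e$-derivative to be a transverse holomorphic vector field. Gluing small enough neighbourhoods of the pieces along these maps gives $S$.
\end{proof}

Fix such an $S$, and let $f\in H^0(\cO_S(C))$ be the equation of $C$. We use the following local facts, which hold equally for Douady spaces \cite{dCM}. The spaces $S^{[n]}$ and $S^{[n,n+1]}$ are smooth of dimensions $2n$ and $2n+2$, and reduced subschemes are dense in them \cite{Che}. The punctual Hilbert scheme $\Hilb^k(S,w)$ is irreducible of dimension $k-1$ \cite{Bri}. Dimensions of spaces and cycles are always complex dimensions.

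\subsection{Correspondences}
Let $p:\Gamma\to S^{[n]}$ be an analytic map and let $\zeta\in H^{\BM}_*(\Gamma)$. We regard $\alpha\in H_*(C^{[n]})$ as a class in $H^*(S^{[n]},S^{[n]}\sm C^{[n]})$ and put
\[
\zeta\cdot\alpha=p^*\alpha\cap\zeta\in H_*^{\BM}(p^{-1}C^{[n]}).
\]
In the language of \cite{FM}, the smoothness of $S^{[n]}$ makes $\zeta$ a bivariant class for $p$, and we are using its restriction to $C^{[n]}$.

This product commutes with proper pushforward of $\zeta$ and with cap products. Two such operations compose by intersecting the two classes over the middle Hilbert scheme. A bivariant class for a proper map also pulls back the homology of pairs of open subsets, compatibly with long exact sequences.

For a section $\sigma$ of a vector bundle, $\eu(\sigma)$ denotes the Euler class with supports in the zero locus. For sections of line bundles we have $\eu(\sigma\sigma')=\eu(\sigma)+\eu(\sigma')$.

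\subsection{The operators}
Let $\Gamma_k\subset S^{[n]}\times S^{[n+k]}\times S$ be the closure of the set of $(Z,Z',w)$ such that $Z'$ is the disjoint union of $Z$ and a subscheme supported at $w$. It has dimension $2n+k+1$, and $\Gamma_1=S^{[n,n+1]}$. Call the three projections $p,q,\rho$. If $Z'\subset C$, then $Z\subset C$ and $w\in C$. So for $\alpha\in H_*(C^{[n+k]})$ we can define
\[
\mu_{-k}(\gamma)\alpha=p_*\big(\rho^*\gamma\cap([\Gamma_k]\cdot\alpha)\big),\qquad \mu_-(\gamma)=\mu_{-1}(\gamma).
\]

Let $\cL$ be the line bundle on $\Gamma_1$ with fibre $I_Z/I_{Z'}$. Over $p^{-1}C^{[n]}$ the equation $f$ lies in $I_Z(C)$, so it defines a section $\sigma$ of $\cL\otimes\rho^*\cO_S(C)$. This section vanishes exactly where $Z'\subset C$. For $\alpha\in H_*(C^{[n]})$ we define
\[
\mu_+(\gamma)\alpha=q_*\big(\rho^*\gamma\cap\eu(\sigma)\cap([\Gamma_1]\cdot\alpha)\big).
\]

\begin{lemma}\label{push}
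In $H_*(C^{[n]}\times C)$ we have $(p,\rho)_*\big(\eu(\sigma)\cap([\Gamma_1]\cdot\alpha)\big)=\alpha\times[C]$.
\end{lemma}
\begin{proof}
Evaluation at $w$ is a map $\ev:\cL\to\cO$, which vanishes exactly where $w\in Z$. We have $\ev\cdot\sigma=\rho^*f$, so $\eu(\sigma)=\rho^*\eu(f)-\eu(\ev)$ with supports in $\rho^{-1}C$. The first term contributes $\alpha\times[C]$, because $\Gamma_1\to S^{[n]}\times S$ is proper and bimeromorphic. The cycle $\eu(\ev)\cap[\Gamma_1]$ has dimension $2n+1$. Its pushforward to the $2n$-dimensional space $\{(Z,w):w\in Z\}$ vanishes, so the second term contributes nothing.
\end{proof}

The operators are local in two senses. First, if $S_1,S_2\subset S$ are disjoint open sets, then over $S_1^{[a]}\times S_2^{[b]}$ the part of each correspondence with $w\in S_2$ is the product of $S_1^{[a]}$ and the correspondence for $S_2$. Second, if $z\in D_i$ is a smooth point of $D$, then $\eta_i$ lifts to $H^2(C,C\sm z)$. The operators with $\gamma=\eta_i$ are therefore given by bivariant classes on the locus $w=z$, and we say that they are \emph{computed at $z$}.

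\section{Proof of (ii) and (iii) from the commutation relations}\label{sec:main}
In this section we assume Theorem \ref{main} (i).

\begin{lemma}[{\cite[Lemma 3.1]{Ren}}]\label{weyl}
Let $\partial,x$ be operators on a $\QQ$-vector space $V$, with $[\partial,x]=\id$ and $\partial$ locally nilpotent. Then $V=\ker\partial\otimes\QQ[x]$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{main} (ii)]
Apply the lemma to $(\mu_-[\pt],\mu_+[C])$ on $V(C)$, and then to $(\mu_-[C],\mu_+[\pt])$ on $\ker\mu_-[\pt]$.
\end{proof}

At a smooth point $z\in D_i$ of $D$, choose coordinates $(s,e)$ on $S$ with $C=\{e^{m_i}=0\}$. Then $P_z=\{s=0\}\cap C$ is a Cartier divisor on $C$ of length $m_i$. Multiplying ideals by $\cO_C(-P_z)$ gives maps $C^{[n]}\to C^{[n+m_i]}$. Up to homotopy they depend only on $i$, so they define commuting operators $\tau_i$ on $V(C)$.

\begin{lemma}\label{tau}
The operator $\tau_i$ commutes with every $x_j$, and $(\tau_i-x_i^{m_i})^{n+1}$ annihilates $H_*(C^{[n]})$.
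\end{lemma}
\begin{proof}
Write $m=m_i$, and compute $x_j$ at a point other than $z$. Shrink $S$ so that the disc $\{s=0\}$ is closed in it. Let $T\subset S^{[n]}\times S^{[n+m]}$ be the space of pairs which agree away from this disc and satisfy $sI_Z\subset I_{Z'}\subset I_Z$ along it.

Near the disc, such pairs correspond to the invariant ideals $I_{Z'}\oplus\sqrt s\,I_Z$ on the branched double cover. Hence $T$ is locally the product of a Hilbert scheme of $S\sm\{s=0\}$ and the fixed locus of an involution on a manifold. In particular $T$ is smooth.

Where $w$ is not on the disc, the two pullbacks of $\Gamma_1$ to $T$ coincide, and by the product description both are transverse. They thus carry the same bivariant class over $T$, namely the fundamental class. Restrict along $C^{[n]}\to T$, $Z\mapsto(Z,Z+P_z)$. The two sections $\sigma$ also agree, so $x_j\tau_i=\tau_ix_j$.

Now put $\nu=\tau_i-x_i^m$. For a finite set $F\subset D_i$ of smooth points of $D$, let $O_F$ be the open set of subschemes of $C$ whose support does not contain $F$. Let $V_F\subset V(C)$ be the kernel of the map to homology relative to $O_F$. If $z\notin F$, then $\nu$, computed at $z$, acts on this relative homology.

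On classes coming from $H_*(O_{\{z\}},O_{\{z\}}\cap O_F)$, locality shows that $\tau_i$ and $x_i^m$ are both exterior products with classes in $H_0(\Hilb^m(C,z))$. Both classes have degree $1$, the second by Lemma \ref{push}. They are equal because $\Hilb^m(C,z)=\Hilb^m(S,z)$ is connected. So $\nu$ annihilates such classes.

Since $O_{F\cup\{z\}}=O_{\{z\}}\cup O_F$, excision and the exact sequence of a triple give $\nu V_{F\cup\{z\}}\subset V_F$. Finally $V_\varnothing=0$, while $H_*(C^{[n]})\subset V_F$ if $|F|=n+1$.
\end{proof}

Let $\cK$ be the sheaf of total fractions of $C$. It is an $\cO_D$-algebra through \eqref{split}. Fix $n\in\ZZ$, and let $B$ be $C$ or $D$. A \emph{$B$-lattice} is a coherent $\cO_B$-submodule $K\subset\cK$ which equals $\cK$ at the generic points, is contained in $\cO_C$ away from $\Sigma$, and has $\chi(K)=\chi(\cO_C)-n$. Bounding the poles along $\Sigma$ exhibits the space $X_B$ of $B$-lattices as an increasing union of projective Quot schemes.

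\begin{lemma}\label{lattices}
The maps $X_C\to\cJ_n$ and $X_D\to\cM_n$ are isomorphisms on integral homology.
\end{lemma}
\begin{proof}
By descent it suffices to prove this after base change to a connected affine scheme $T$ of finite type, carrying a family $K$. We are then considering the space of fibrewise injective maps $\psi:K\to\cO_C$ over $B\sm\Sigma$.

As $B$ is Gorenstein and $K$ is fibrewise pure, $K^\vee=\mathcal Hom(K,\cO_B)$ is flat over $T$ and commutes with base change. Its sections over $T\times(B\sm\Sigma)$ form a projective $\cO(T)$-module, as one sees by filtering by order of pole. Away from $\Sigma$ the sheaf $\cO_C$ is a summand of a free $\cO_B$-module, so the module of all maps $\psi$ is projective as well. It has countably infinite rank, and is therefore free \cite{Bas}. Our space is thus the complement of a closed cone in $T\times\mathbb A^\infty$.

Let $\varphi$ be a function on $B\sm\Sigma$ which is nonconstant on every component. Over each point of $T$ there is an injective $\psi$, and all nonzero elements of $\CC[\varphi]\psi$ are injective. So for any $c$ there is a $c$-dimensional subspace meeting the cone only in $0$, and this is an open condition on $T$.

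For large $N$ the cone therefore has codimension at least $c$ in every fibre of $T\times\mathbb A^N$. Its complement is smooth over $T$ with $(2c-2)$-connected fibres, so it has the homology of $T$ in degrees below $2c-1$. Now let $c\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (iii)]
Let $P$ be an effective Cartier divisor on $C$ with support $\Sigma$ and length $h$. Then $X_C=\varinjlim_N C^{[n+Nh]}$, where the maps add $P$. Adding small constants to its local equations deforms $P$ to a sum of divisors $P_z$. So the transition maps act on homology by $\prod\tau_i^{h_i}$, with all $h_i>0$. Lemmas \ref{lattices} and \ref{tau} give
\[
\bigoplus_{n\in\ZZ}H_*(\cJ_n)=V(C)[\tau_1^{-1},\dots,\tau_\ell^{-1}]=V(C)[x_1^{-1},\dots,x_\ell^{-1}],
\]
and $AJ_*$ is the localisation map. Since $[\mu_-[C],x_i]=\id$, each $x_i$ is injective by Lemma \ref{weyl}. Hence so is $AJ_*$.

Take $z\in D_1\sm\Sigma$. The spaces $K|_{P_z}$ form a vector bundle of rank $m_1$ on $\cJ_n$, and we put $\omega=-c_1(K|_{P_z})/m_1$. Restricting $0\to I_{Z'}\to I_Z\to\cL\to0$ to $P_z$ gives $q^*\omega-p^*\omega=\rho^*\eta_1$ on $C^{[n,n+1]}$. Cap product with $\omega$ thus satisfies $[\omega,\mu_+(\gamma)]=\mu_+(\gamma\eta_1)$.

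It follows that $u=x_1^{-1}\mu_+[C]$ satisfies $[\omega,u]=\id$ on $H_*(\cJ_0)$. By Lemma \ref{weyl}, $\omega$ is surjective and $\ker\omega\cong\coker u$. The $\mathbb G_m$-torsor of $\det(K|_{P_z})$ is a gerbe over $J$ with finite cyclic band, so its Gysin sequence gives $H_*(J)=\ker\omega$.

It remains to compute $\coker u$. The operators $x_i-x_1$ commute with $\mu_\pm[\pt]$ and $\mu_\pm[C]$, so they preserve $W$. By (ii), $\coker u$ is the part with $n=0$ of the localisation of $W\otimes\QQ[x_1^{\pm1}]$ at the operators $x_1+(x_i-x_1)$. Setting $x_1=1$ gives the result.
\end{proof}

Let $W_m=W\cap H_*(C^{[m]})$, and let $F^mH_*(J)$ be the localisation of $\bigoplus_{k\ge m}W_k$. The operators $x_i-x_1$ raise the number of points, so $\gr_F^mH_*(J)=W_m$. Proposition \ref{macdonald} therefore follows from Theorem \ref{main}.

\section{Proof of the commutation relations}\label{sec:rel}

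\subsection{Operators of opposite sign}
Let $Z_0,Z_1,Z_2,Z_3$ denote subschemes of $S$ of lengths $n-1,n,n+1,n$. The two compositions are supported on
\[
X=\{Z_1\subset Z_2\supset Z_3\},\qquad Y=\{Z_1\supset Z_0\subset Z_3\}.
\]
On either space, let $w$ be the point added and $w'$ the point removed in passing from $Z_1$ to $Z_3$. There are three loci to consider.
\begin{itemize}
\item Where $w\ne w'$, the spaces $X$ and $Y$ are identified by $Z_0=Z_1\cap Z_3$ and $Z_2=Z_1\cup Z_3$. They are locally a product of two nested Hilbert schemes, hence smooth of dimension $2n+2$.
\item Where $w=w'$ and $Z_1\ne Z_3$, a point is determined by the pair $(Z_1,Z_3)$. These two subschemes have the same cycle, so this locus has dimension at most $2n$.
\item Where $Z_1=Z_3$, we get $S^{[n,n+1]}\subset X$ and $S^{[n-1,n]}\subset Y$, of dimensions $2n+2$ and $2n$.
\end{itemize}
Both fibre products have expected dimension $2n+2$. They are transverse at a general point of each component of this dimension, since all the subschemes are reduced there.

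Let $Q$ be the closure of the locus $w\neq w'$ in the space of quadruples $(Z_0,Z_1,Z_2,Z_3)$. It is proper over $X$ and $Y$. Suppressing pushforwards, the intersection classes are $[Q]+[S^{[n,n+1]}]$ on $X$ and $[Q]$ on $Y$. Write $\sigma_{ij}$ for the section $\sigma$ attached to $Z_i\subset Z_j$. Then $[\mu_-(\gamma'),\mu_+(\gamma)]\alpha$ is obtained from
\[
\eu(\sigma_{12})\cap([S^{[n,n+1]}]\cdot\alpha)+\big(\eu(\sigma_{12})-\eu(\sigma_{03})\big)\cap([Q]\cdot\alpha)
\]
by capping with $\gamma$ at $w$ and $\gamma'$ at $w'$, and pushing forward along $Z_3$. By Lemma \ref{push}, the first term gives $(\int_C\gamma\gamma')\alpha$.

On $Q$ there is a natural map of line bundles $\theta:I_{Z_1}/I_{Z_2}\to I_{Z_0}/I_{Z_3}$, which vanishes exactly where $Z_1=Z_3$. Where $Z_1\subset C$ we have $\sigma_{03}=\theta\sigma_{12}$. So the second term equals $-(\eu(\theta)\cap[Q])\cdot\alpha$ in the homology of the locus $Z_1,Z_3\subset C$.

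The cycle $\eu(\theta)\cap[Q]$ has dimension $2n+1$. Forgetting $Z_0$ and $Z_2$ maps its support to the space $\{Z_1=Z_3,\ w=w'\in Z_1\}$, which has dimension $2n$. The second term therefore contributes zero.

\subsection{Operators of the same sign}
Both compositions of $\mu_{-k}(\gamma)$ and $\mu_{-l}(\gamma')$ are given by classes of dimension $2n+k+l+2$ on
\[
\Theta=\{(Z,Z'',w,w'): Z\in S^{[n]},\ Z\subset Z'',\ [Z'']=[Z]+kw+lw'\}.
\]
On the open set where $w$, $w'$ and $Z$ are pairwise disjoint, both are the fundamental class, by locality.

The complement has smaller dimension. Indeed, $Z$ and $Z''$ agree away from $w$ and $w'$. Consider a point at which $Z$ has length $j$ and $Z''$ has length $j+c>j$. It contributes $c+1$ parameters if $j=0$, and at most $2+(j-1)+(j+c-1)=2j+c$ otherwise. So the total is at most $2n+k+l$ plus the number of points in the set $\{w,w'\}\sm Z$. The two classes are therefore equal, and the operators commute.

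For $\mu_+(\gamma)$ and $\mu_+(\gamma')$ we use the same class, with $k=l=1$. The product of the two Euler classes is the Euler class of the section $f$ of the rank $2$ bundle with fibre $H^0((I_Z/I_{Z''})(C))$. This is pulled back from $\Theta$, so again the order is irrelevant. This proves Theorem \ref{main} (i).

\section{Sheaves on the reduced curve}\label{sec:reduced}
Enlarge $\Sigma$ so that $\Sigma=\varphi^{-1}(\infty)$ for a finite map $\varphi:D\to\PP^1$. If $C$ is irreducible and a point $z\notin\Sigma$ is given beforehand, we use two sections of $\cO_D(Nz)$, $N\gg0$, to arrange also that $\varphi^{-1}(0)=\{z\}$. In that case let $X_B^\circ\subset X_B$ be the open set of lattices equal to $\cO_C$ near $z$.

\begin{prop}\label{compare}
The inclusions $X_C\supset X_C\cap X_D\subset X_D$ are isomorphisms on integral homology. For irreducible $C$ the same holds for $X_C^\circ$ and $X_D^\circ$.
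\end{prop}
\begin{proof}
Let $\cO'=\cO_C\cdot\cO_D\subset\cK$ and $\mathfrak n=\cO'\cap e\cK$. Then $\cO'=\cO_C+\mathfrak n=\cO_D+\mathfrak n$, and $\cO'$ is finite over both $\cO_C$ and $\cO_D$. The intersection $X_0=X_C\cap X_D$ consists of the lattices stable under $\mathfrak n$, and it is closed in both spaces.

We exhaust all these spaces by Quot schemes of the sheaves $\cO'(N\varphi^*\infty)$. Pushing forward the cycle of the quotient by $\varphi$ gives a map $\pi$ from each Quot scheme to a symmetric power of $\PP^1$. We view $\pi(K)$ as a polynomial $F_K\in\CC[\varphi]$, defined up to scalar. Then $X_B^\circ$ is given by $F_K(0)\ne0$.

Let $X'\subset X_D$ be the closed subset where $eK\subset K$ away from $\Sigma$.

\emph{Step 1: $H_*(X,X_0;\ZZ)=0$ for $X=X_C$ and for $X=X'$.}
We claim that there is a $d_0$ such that, if $a\in\CC[\varphi]$ has degree $d\ge d_0$, then $\cO_B[ae]\supset\mathfrak n$ at every point of $\Sigma$. Note that $a/\varphi^d$ is a unit of $\cO_D$ at such a point. The ring $\cO_D[ae]$ contains $\sum_{k\ge1}\cO_D\varphi^{kd}e^k$. We have $\varphi^{-c}\cO'\subset\cO_C$ at $\Sigma$ for some $c$, so $\cO_C[ae]$ contains $\varphi^{d-c}e\cO'$. In both cases these modules increase with $d$ and exhaust $e\cK$. As $\mathfrak n$ is coherent, the claim follows.

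Let $G$ be the vector group of all $\exp(ae)$ with $a$ in the span of $\varphi^{d_0},\dots,\varphi^{d_0+g-1}$. It acts on $X$ and preserves $X_0$. If $\exp(ae)K=K$, then taking logarithms gives $aeK\subset K$. By the claim, $G$ acts freely on $X\sm X_0$.

Any projective subvariety of $X$ lies in a $G$-invariant one $Y$, namely the closure of the union of its translates. As $G$ acts by automorphisms of the module $\cO_{C\sm\Sigma}$, it preserves the fibres of $\pi$ on $Y$. A variety with a free $G$-action has a finite stratification by varieties of the form $G\times T$, so its compactly supported cohomology vanishes below degree $2g$.

The Leray spectral sequence of $\pi$ now shows that the cohomology of the pair $(Y,Y\cap X_0)$ vanishes below degree $2g$. The same is true over any open subset of the target of $\pi$. Since $g$ is arbitrary, Step 1 follows, also in the punctured case.

\emph{Step 2: $H_*(X_D,X';\ZZ)=0$.}
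Let $m=\max m_i$. For $0\ne\delta\in\CC[\varphi]$, let $g_\delta$ be the $\cO_D$-linear automorphism of $\cK$ with $g_\delta(e^k)=\delta^{m-k}e^k$. We have $eg_\delta=g_\delta\delta e$. So $(K,\delta)\mapsto g_\delta K$ is a map of pairs
\[
(X_D,X')\times(\CC[\varphi]\sm0)\to(X_D,X').
\]
It is homotopic to the projection, because $\CC[\varphi]\sm0$ is contractible and $g_1=\id$. If $F_K$ divides $\delta$, then $\delta\cO_C\subset K$ away from $\Sigma$, and so $g_\delta K\in X'$.

Let $Y\subset X_D$ be one of the Quot schemes. The pairs $(K,\delta)$ with $K\in Y$ and $0\neq\delta\in F_K\cdot\CC[\varphi]_{<c}$ form the complement of the zero section in a rank $c$ bundle on $Y$. For large $c$, a given class in $H_*(Y,Y\cap X';\ZZ)$ lifts to this space, which our map sends into $X'$. The class therefore vanishes in $H_*(X_D,X';\ZZ)$.

In the punctured case we use the convex set of $\delta$ with $\delta(0)=1$, and the lift $\delta=F_K/F_K(0)$.
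\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (iv)]
The first claim follows from Lemma \ref{lattices} and Proposition \ref{compare}. Define $\omega$ on $\cM_0$ as on $\cJ_0$, using the fibre $K|_z$. If $P_z$ is cut out by a local coordinate of $D$, the two classes agree on $X_0$. Hence $\omega$ is surjective on $H_*(\cM_0)$, and the Gysin sequence gives $H_*(M)=\ker\omega\cong H_*(J)$.
\end{proof}

\section{Multiple curves}\label{sec:multiple}
Now $C$ is irreducible of multiplicity $r$, the point $z$ is as in Section \ref{sec:reduced}, and $U=C\sm z$.

\subsection{The cohomology of the stack of sheaves}
Write $\cM=\cM_0$, and let $\cM^{\mathrm{fr}}\to\cM$ be the frame bundle of $K|_z$. The classes $c_k=c_k(K|_z)$ and $\kappa_k=\ch_{k-1}R\Gamma(D,K)$ make $H^*(\cM)$ a module over
\[
R=\QQ[c_1,\dots,c_r,\kappa_2,\dots,\kappa_r].
\]

Let $\wt D$ be the normalisation of $D$, with genus $\wt g$ and structure sheaf $\wt\cO$. By \cite{AB}, the cohomology of any component of the stack of rank $r$ bundles on $\wt D$ is a free graded commutative algebra. Its generators may be taken to be the analogous classes $c_k,\wt\kappa_k$, together with the $2\wt gr$ odd K\"unneth components of $\ch_1,\dots,\ch_r$ of the universal bundle.

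Let $\mathfrak c$ be the conductor, and put $G=GL_r(\wt\cO/\mathfrak c)$, a connected group. Let $\overline Y_j$ be the projective variety of $\cO_D$-submodules of colength $j$ in $(\wt\cO/\mathfrak c)^r$. Let $Y_j\subset\overline Y_j$ be the open set of submodules which generate over $\wt\cO$, and put $Y=\coprod Y_j$.

Let $\cQ_j$ be the stack of pairs $\mathfrak cL\subset K\subset L$, where $K\in\cM$, $L$ is a bundle on $\wt D$, and $L/K$ has length $j$. It is a $\overline Y_j$-bundle over a component $\cB_j$ of the stack of bundles. It is also proper over $\cM$, since $L\subset K(P)$ for a fixed Cartier divisor $P$ on $D$.

Let $\cM^j$ be the union of the images of $\cQ_0,\dots,\cQ_j$. This is the closed substack where $\wt\cO K/K$ has length at most $j$, and these substacks form a finite filtration of $\cM$. The map $\cQ_j\to\cM^j$ is bijective over $\cM^j\sm\cM^{j-1}$, whose preimage is the locus $L=\wt\cO K$. Hence
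\begin{equation}\label{strata}
H^*(\cM^j,\cM^{j-1})=H^*(\cB_j,\cF_j),
\end{equation}
where $\cF_j$ is pulled back from a complex on $BG$ with constant cohomology sheaves $H^*_c(Y_j)$.

The same argument applies to $\cM^{\mathrm{fr}}$. It gives the coefficientwise bound
\begin{equation}\label{bound}
\sum_i\dim H^i(\cM^{\mathrm{fr}})\,t^i\le\frac{\prod_{k=1}^r(1+t^{2k-1})^{2\wt g}}{\prod_{k=2}^r(1-t^{2k-2})}\sum_i\dim H_c^i(Y)\,t^i.
\end{equation}

\begin{prop}\label{rank}
The $R$-module $H^*(\cM)$ is finitely generated of rank $\beta^r$.
\end{prop}
\begin{proof}
The module \eqref{strata} is finite over $\QQ[c,\wt\kappa]$. On $\cQ_j$ we have $\wt\kappa_k-\kappa_k=\ch_{k-1}(L/K)$. This class comes from $H^*_G(\overline Y_j)$, which is finite over $H^*(BG)$, so it is integral over $\QQ[c]$. Thus \eqref{strata} is finite over $R$, and so is $H^*(\cM)$.

To find the rank we restrict to direct sums. Let $\cN$ be a component of the stack of $r$-tuples $(K_1,\dots,K_r)$ of rank $1$ torsion free sheaves whose sum lies in $\cM$. Then
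\[
H^*(\cN)=H^*(J_D)^{\otimes r}[y_1,\dots,y_r],\qquad y_i=c_1(K_i|_z).
\]
For $d$ in the lattice $\Lambda=\{d\in\ZZ^r:\sum d_i=0\}$, define $\iota_d:\cN\to\cM$ by $\bigoplus K_i(d_iz)$. The substack $\cN^j=\iota_d^{-1}\cM^j$ is independent of $d$.

We claim that $\iota_d^*\alpha$ is a polynomial function of $d$ for every $\alpha\in H^*(\cM^j,\cM^i)$. Fix $a\ne b$ and $N$ distinct smooth points of $D$. At each of them, twist the $a$-th summand up by the point, and take a colength $1$ subsheaf of the sum of the $a$-th and $b$-th summands. This maps a $(\PP^1)^N$-bundle over $\cN$ to $\cM$, respecting the filtrations.

The alternating sum of the restrictions of $\alpha$ to the $2^N$ coordinate sections is $\pm(y_a-y_b)^N$ times the fibre integral of $\alpha$. It therefore vanishes if $2N>\deg\alpha$. Moving the points to $z$ identifies this sum with the $N$-th difference of $\iota_d^*\alpha$ in the direction which raises $d_a$ and lowers $d_b$. This proves the claim.

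Let $\FF=\QQ(y_1,\dots,y_r)$. For a $\QQ[y]$-module $E$, write $\Pol E$ for the space of polynomial functions $\Lambda\to E\otimes_{\QQ[y]}\FF$. We have constructed maps
\begin{equation}\label{restrict}
H^*(\cM^j,\cM^i)\otimes_{\QQ[c]}\FF\to\Pol H^*(\cN^j,\cN^i),
\end{equation}
compatible with long exact sequences. We show that they are isomorphisms. By the five lemma we may take $i=j-1$.

Let $\wt\cN$ be a component of the stack of $r$-tuples of line bundles on $\wt D$ whose sum lies in $\cB_j$. For any bounded constructible complex $\cF$ on $BG$, the same construction gives
\begin{equation}\label{restrict2}
H^*(\cB_j,\cF)\otimes_{\QQ[c]}\FF\to\Pol H^*(\wt\cN,\cF).
\end{equation}
Suppose first that $\cF=\QQ$. The odd generators map to the classes $\sum_iy_i^{k-1}\theta_i/(k-1)!$, where $\theta$ runs through a basis of $H^1(\Pic^0\wt D)$ and $\theta_i$ is its pullback from the $i$-th factor. The class $\wt\kappa_k$ maps to
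\begin{equation}\label{linear}
\sum_id_iy_i^{k-1}/(k-1)!+(\text{a class independent of }d).
\end{equation}
The Vandermonde determinant is invertible in $\FF$, so \eqref{restrict2} is an isomorphism in this case. As $G$ is connected, it is an isomorphism for every $\cF$ by d\'evissage.

Now take $\cF=\cF_j$. By the localisation theorem for the diagonal torus, we may replace $Y_j$ by its fixed locus on the right of \eqref{restrict2}. This locus parametrises sums of rank $1$ submodules with colengths $j_1+\dots+j_r=j$. The right side thus becomes $\Pol H^*(\cN^j,\cN^{j-1})$, after a translation of $d$ on each summand $(j_1,\dots,j_r)$. By \eqref{strata}, the map \eqref{restrict} is an isomorphism.

In particular $H^*(\cM)\otimes_{\QQ[c]}\FF\cong\Pol H^*(\cN)$. Here $\kappa_k$ acts by an expression of the form \eqref{linear}, and the linear terms for $k=2,\dots,r$ are coordinates on $\Lambda\otimes\FF$. Filtering by degree in $d$ shows that this module is free of rank $\beta^r$ over $\FF[\kappa_2,\dots,\kappa_r]$.
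\end{proof}

\subsection{The punctured curve}
Take coordinates $(s,e)$ at $z$ as before. For small $\epsilon$, let $\Delta_\epsilon=\{|s|<\epsilon\}\subset C$ and $U_\epsilon=C\sm\overline\Delta_\epsilon$.

\begin{proof}[Proof of Theorem \ref{multiple} (i)]
We first show that $U_\epsilon^{[n]}\subset U^{[n]}$ is an isomorphism on homology. Given $Z\in C^{[n]}$, choose $\epsilon'\in(\epsilon,2\epsilon)$ such that $Z$ avoids $|s|=\epsilon'$. The vector field equal to $s\partial_s$ on $|s|<\epsilon'$ and to $0$ elsewhere induces a vector field on $S^{[n]}$ near $Z$, which preserves the ideal of $C^{[n]}$.

Glue these fields by a partition of unity. The resulting flow preserves $C^{[n]}$ and moves points radially away from $z$, with $\log|s|$ increasing at unit speed on $\overline\Delta_\epsilon\sm z$. In positive time it preserves $U_\epsilon^{[n]}$, and it eventually carries any compact subset of $U^{[n]}$ into this set. The assertion follows.

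For $k\le r$ and $z'\in\Delta_\epsilon\sm z$ we have $\Hilb^k(S,z')\subset C^{[k]}$. We may therefore define
\[
\xi_k\alpha=\alpha\times[\Hilb^k(S,z')],\qquad\alpha\in H_*(U_\epsilon^{[n]}).
\]
These operators are independent of $\epsilon$ and $z'$, and they commute.

By locality, $[\mu_{-k}(1),\xi_l]$ is the exterior product with $\mu_{-k}(1)[\Hilb^l(S,z')]$. This class comes from $H_{2(l-k)}(\Hilb^{l-k}(S,z'))$, which vanishes for $l\ne k$. For $l=k$ it is the intersection number of $\Hilb^k(S,z')$ with the locus of all punctual subschemes, which is $(-1)^{k-1}k$ by \cite{ES}. Lemma \ref{weyl} gives $V(U)=W^\circ\otimes\QQ[\xi_1,\dots,\xi_r]$.

We have $X_C^\circ=\varinjlim U^{[Nh]}$, where the maps add the divisor $P$ of Section \ref{sec:main}. Deforming $P$ into $\Delta_\epsilon\sm z$ shows that they act on homology by $\xi_1^h$. Also $X_D^\circ\to\cM^{\mathrm{fr}}$ is an isomorphism on homology, by the proof of Lemma \ref{lattices}: the maps $\psi$ inducing a given frame at $z$ form an affine space, and all of them are injective. Proposition \ref{compare} now gives
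\[
W^\circ\otimes\QQ[\xi_2,\dots,\xi_r]\cong H_*(\cM^{\mathrm{fr}}).
\]
Since $\xi_k$ has homological degree $2k-2$, letting $t\to1$ in \eqref{bound} yields
\begin{equation}\label{upper}
\dim W^\circ\le4^{\wt gr}\dim H_c^*(Y).
\end{equation}
In particular $W^\circ$ is finite dimensional.
\end{proof}

\subsection{Filling in the puncture}
Put $L_j=H_*(\Delta_\epsilon^{[j]},\Delta_\epsilon^{[j]}\sm\Hilb^j(C,z))$ and $L=\bigoplus L_j$. The operators $\mu_{-k}(\eta_1)$, computed at $z$, act on $L$.

\begin{lemma}\label{local}
The graded dual $L^\vee$ is free of rank $1$ over $\QQ[b_1,\dots,b_r]$.
\end{lemma}
\begin{proof}
Rescaling $s$ identifies $L_j$ with the Borel--Moore homology of the Hilbert scheme of $j$ points of $\{e^r=0\}\subset\CC^2$. In this model each operator may be computed at any point of the line $e=0$.

Stratify this Hilbert scheme by the Jordan type $\lambda$ of $e$ on $\cO_Z$, a partition of $j$ with parts at most $r$. Each stratum is an affine bundle over a product of symmetric powers of the line, and has dimension $j$ \cite[Ch.\ 7, 9]{Nak}. Its general point is a disjoint union of punctual subschemes of lengths $\lambda_1,\lambda_2,\dots$. The classes $[\lambda]$ of the closures thus form a basis of $L_j$.

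Let $\lambda'$ be another such partition, and compute the factors of $\prod_i\mu_{-\lambda_i'}(\eta_1)$ at distinct points. For reasons of support, its value on $[\lambda]$ is zero unless $\lambda'$ is obtained by merging parts of $\lambda$. If $\lambda'=\lambda$, the value is $\prod_i(-1)^{\lambda_i-1}\lambda_i/r$, by locality and \cite{ES}. So the pairing between $L_j$ and the monomials of weight $j$ in the $b_k$ is triangular and nondegenerate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{multiple} (ii)]
Filter $C^{[n]}$ by the open sets $O_j$ of subschemes with length at most $j$ at $z$. The sets $O_{j-1}\cup(U_\epsilon^{[n-j]}\times\Delta_\epsilon^{[j]})$ exhaust $O_j$ as $\epsilon\to0$. Excision therefore gives
\[
H_*(O_j,O_{j-1})=H_*(U^{[n-j]})\otimes L_j.
\]
The operator $\mu_{-k}(1)$ preserves the filtration. On this group it acts through the first factor, since removing points from $\Delta_\epsilon$ lands in $O_{j-1}$. The operator $\mu_{-k}(\eta_1)$, computed at $z$, lowers $j$ by $k$ and acts through the second factor.

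Dualising gives a spectral sequence of $A$-modules converging to $\Vc(C)$, with first page $V(U)^\vee\otimes L^\vee$. By part (i) and Lemma \ref{local}, this page is free of finite rank $\dim W^\circ$. Hence $\Vc(C)$ is finitely generated, \eqref{series} holds, and the rank is $N(1,1)\le\dim W^\circ$.

By Theorem \ref{main}, the Betti numbers of $C^{[n]}$ converge to those of $\cM$. The Poincar\'e series of $\cM$ is thus
\[
\frac{N(1,t)}{\prod_{k=2}^r(1-t^{2k-2})\prod_{k=1}^r(1-t^{2k})}.
\]
The denominator is that of the Hilbert series of $R$, so Proposition \ref{rank} gives $N(1,1)=\beta^r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{multiple} (iii)]
A nonzero differential on a free $A$-module lowers the rank. If $\dim W^\circ=\beta^r$, the spectral sequence therefore degenerates, and $\Vc(C)$ is free.

Suppose the singularities are as stated. By the product formula \cite[\S4.15]{Ngo}, $J_D$ is homeomorphic to the quotient of $\Pic^0D\times\prod_wX_w$ by $\ker(\Pic^0D\to\Pic^0\wt D)\times\prod_w\Lambda_w$. Here $w$ runs over the singular points, $X_w$ is the space of degree $0$ fractional ideals at $w$, and $\Lambda_w$ is a free abelian group acting freely on $X_w$.

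The homomorphisms $\Lambda_w\to\Pic^0D$ can be deformed to trivial ones, and $\Pic^0D\to\Pic^0\wt D$ splits as a map of real Lie groups. So $J_D$ is homotopy equivalent to $\Pic^0\wt D\times\prod X_w/\Lambda_w$, and
\[
\beta=4^{\wt g}\prod_w\beta_w,\qquad\beta_w=\dim H^*(X_w/\Lambda_w).
\]
The variety $Y$ is also a product of local factors $Y^w$. By \eqref{upper}, it suffices to show that $\dim H_c^*(Y^w)\le\beta_w^r$.

At a node, $X_w/\Lambda_w$ is a nodal cubic and $\beta_w=3$. The variety $Y^w$ parametrises subspaces of $\CC^r\oplus\CC^r$ which surject onto both summands. Those of codimension $k$ form a bundle over a Grassmannian, whose fibre is the space of surjections $\CC^r\to\CC^k$. The total Betti number is at most $\sum_k\binom rk2^k=3^r$.

For $x^a=y^b$, it is shown in \cite[\S1.2]{HJO1} that the Bia\l ynicki-Birula strata of $Y^w$ are affine bundles over iterated Grassmannian bundles. So $H_c^*(Y^w)$ is even, and its dimension is $\chi(Y^w)$. Passing to the fixed points of the diagonal torus gives $\chi(Y^w)=\chi(X_w)^r\le\beta_w^r$.
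\end{proof}

\begin{proof}[Proof of Corollary \ref{punctual}]
Choose an integral rational curve $D$ which is smooth away from one point $w$, where it has the given germ. Embed it in a smooth algebraic surface $S$ \cite{AK}, and let $C=rD$.

The curve $C\sm w$ is the product of $\Spec\CC[e]/(e^r)$ and the complement of $b$ points in $\PP^1$. Stratifying as in Lemma \ref{local}, its Hilbert schemes have generating series
\[
\prod_{k=1}^r(1-\LL^{k-1}v^k)^{b-1}(1-\LL^kv^k)^{-1}.
\]
The series in the corollary therefore equals
\[
\prod_{k=1}^r(1-\LL^{k-1}v^k)(1-\LL^kv^k)\cdot\sum_n[C^{[n]}]v^n.
\]
The operators $a_k$ and $b_k$ are now morphisms of mixed Hodge structures, of types $(k-1,k-1)$ and $(k,k)$. So the realisation of this series is the Hodge--Deligne series of the Koszul complex of the $A$-module $\Vc(C)$. By Theorem \ref{multiple} (ii), that complex has finite dimensional homology.
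\end{proof}

\end{document}
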